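\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{\textbf{Quantum Ergodicity of a Schr\"odinger Operator with H\"older Potential on a Flat Torus}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $s<1/2$ we construct a potential of class $C^{s}$ on the square two-torus for which every eigenbasis of the Schr\"odinger operator is quantum ergodic, although the classical flow is completely integrable. Thus the converse of the quantum ergodicity theorem is false for Schr\"odinger operators with H\"older potentials. Moreover, almost all real eigenfunctions converge locally to Berry's Gaussian random wave. The potential can be taken arbitrarily close in $C^{s}$ to any given smooth potential.
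\end{abstract}

\section{Introduction}

We study the eigenfunctions of the operator
\begin{equation}
H=-\Delta+V(x),\qquad x\in\mathbb{T}=\mathbb{R}^{2}/2\pi\mathbb{Z}^{2},
\end{equation}
where $V$ is real and continuous and the measure of $\mathbb{T}$ is normalized to be $1$. Let $\psi_{1},\psi_{2},\dots$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_{1}\leq\lambda_{2}\leq\dots$. The basis is called quantum ergodic if there is a set of indices $j$ of density one along which
\begin{equation}\label{qe}
(A\psi_{j},\psi_{j})\rightarrow\int_{\mathbb{T}}\int_{0}^{2\pi}\sigma_{A}(x,\theta)\,\frac{d\theta}{2\pi}\,dx
\end{equation}
for all classical pseudodifferential operators $A$ of order zero. Here $\sigma_{A}$ is the principal symbol and $\theta$ is the direction of the momentum.

By the theorem of Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Sh,Z87,CdV}, an ergodic geodesic flow has quantum ergodic eigenfunctions. The converse problem \cite[Problem 5]{Z05} asks whether the classical limit of a quantum ergodic system must be ergodic. For every bounded $V$ the classical limit of (1) at high energy is the geodesic flow of $\mathbb{T}$. This flow conserves $\theta$, so each of its ergodic components has measure zero.

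We answer the converse problem in the negative for the operators (1). For each $s\in(0,\frac12)$ we construct a real function $U\in C^{s}(\mathbb{T})$ such that the operator with potential
\begin{equation}\label{V}
V=V_{0}+\kappa U
\end{equation}
has the following properties. Here $\kappa\neq0$ is any real number and $V_{0}$ is any real function with absolutely convergent Fourier series.

Pr.1. Every orthonormal eigenbasis of $H$ is quantum ergodic (Theorem 3).

Pr.2. For every real orthonormal eigenbasis, and $x$ uniformly distributed in $\mathbb{T}$, the random fields
\begin{equation}\label{field}
\Psi_{j}(y)=\psi_{j}(x+\lambda_{j}^{-1/2}y),\qquad y\in\mathbb{R}^{2},
\end{equation}
converge in law, along a set of density one, to the centered Gaussian field with covariance $J_{0}(|y-y'|)$ (Theorem 4). This is the behavior that Berry \cite{Be} conjectured for chaotic systems, in the formulation of \cite{ABL,In}.

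The potential does not depend on the energy, and no choice of basis is involved. We make no claim about the converse problem for smooth metrics or smooth potentials.

The proof has three steps, which occupy Sections 2, 3 and 4.

Step 1. We take for $U$ a sparse random Fourier series whose frequencies are multiples of small Gaussian primes. Two lattice points are in resonance if they lie on the same circle about the origin. We show that on most circles, and for long times, only the resonance terms of $U$ affect the propagator.

Step 2. The resonance terms define a weighted graph on each circle. Locally this graph is close to a Poisson tree whose law is invariant under rotations. We prove that a wave on this tree forgets its initial direction when the mean degree is large.

Step 3. We deduce that the Fourier coefficients of almost every eigenfunction are individually small and are equidistributed on one circle. This gives Pr.1. A bound on additive relations between lattice points then gives Pr.2.

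Zelditch \cite{MOZ} proved that an open set of periodic geodesics excludes quantum ergodicity, and Gomes \cite{Go} excluded it for generic KAM systems. Gutkin \cite{Gu} found quantum ergodic billiards that are not ergodic; they have two ergodic components, which time reversal exchanges. For an integrable flow, equidistribution was obtained by choosing a random basis in large eigenspaces \cite{Z92}, and by Chatterjee and Galkowski \cite{CG} by means of a nonlocal perturbation of the Laplacian. The result closest to ours is due to Kurlberg and Uebersch\"ar \cite{KU}. They proved (\ref{qe}) for almost all new eigenfunctions of a point scatterer on $\mathbb{T}$, and these have density zero in the full spectrum. For $L^{2}$ potentials, equidistribution in position alone is known \cite{Ue}. On the other hand, for generic trigonometric polynomials $V$ each eigenfunction is localized near boundedly many frequencies \cite{Wa}. Gaussian local limits were proved for specially chosen eigenfunctions of the Laplacian on $\mathbb{T}$ \cite{Bo,BW,In}, and for propagated states under perturbations that depend on the energy \cite{IV}. We know of no earlier Schr\"odinger operator with a bounded potential that has an integrable classical limit and satisfies Pr.1, or that has been proved to satisfy Pr.2.

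In Step 1 we use a standard device of periodic perturbation theory, namely the elimination of non-resonance terms and the passage to a finite matrix on the resonance set (see Veliev \cite{Ve}). The trees of Step 2 are related to those of heavy-tailed random matrices \cite{BCC,BG}. Step 3 uses Bourgain's derandomization \cite{Bo} and an arithmetic argument of the kind used by Bombieri and Bourgain \cite{BB}.

We identify $\mathbb{Z}^{2}$ with $\mathbb{Z}[i]$, denote the scalar product by $\xi\cdot\gamma$, and put $e_{\xi}(x)=e^{i\xi\cdot x}$ and $\theta_{\xi}=\arg\xi$, with $\theta_0=0$. A circle is a set $C_{n}=\{\xi\in\mathbb{Z}^{2}:|\xi|^{2}=n\}$. It has $r(n)=O(n^{\varepsilon})$ points for every $\varepsilon>0$, and $\Pi_{n}$ is the projection onto the span of the $e_{\xi}$ with $\xi\in C_{n}$. For a large parameter $\rho$ we put
\[
\Gamma_{\rho}=\{\xi\in\mathbb{Z}^{2}:\rho\leq|\xi|<2\rho\}.
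\]
A straight line contains $O(\rho)$ points of $\Gamma_{\rho}$. The letters $c,C$ denote positive constants independent of $\rho$. Subtracting a constant, we assume that $V_{0}$ has mean zero. Finally, we fix $\alpha$ and $\beta$ with
\begin{equation}\label{ab}
\tfrac12+s<\alpha<\beta<1 .
\end{equation}

\section{The Potential and Asymptotic Formulas for the Propagator}

Let $\mathcal{P}$ be the set of Gaussian primes $a$, taken up to sign, for which $|a|^{2}$ is a prime congruent to $1$ modulo $4$. Put
\[
\mathcal{P}(K)=\{a\in\mathcal{P}:|a|^{2}\leq\log\log K\},\qquad L(K)=\sum_{a\in\mathcal{P}(K)}|a|^{-2},
\]
where $\mathcal{P}(K)$ is empty for $K\leq e$. Hecke's prime number theorem for sectors \cite{He} states that the Gaussian primes are equidistributed in argument. By partial summation, as $K\rightarrow\infty$,
\begin{equation}\label{hecke}
L(K)\rightarrow\infty,\qquad\frac{1}{L(K)}\sum_{a\in\mathcal{P}(K)}|a|^{-2}\delta_{\arg a}\rightarrow\frac{d\theta}{\pi}\quad\text{weakly on }\mathbb{R}/\pi\mathbb{Z}.
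\end{equation}
The frequencies of $U$ are taken from the set
\[
Q=\{\gamma=ma:\ m\in\mathbb{Z}\setminus\{0\},\ a\in\mathcal{P}(|\gamma|)\}.
\]
It has $O(K\log K)$ elements of length at most $K$, and $|m|\geq|\gamma|/\log|\gamma|$ for $\gamma=ma\in Q$. Hence
\begin{equation}\label{sum}
\sum_{\gamma=ma\in Q}|m|^{-1}|\gamma|^{-\alpha}<\infty .
\end{equation}

A nondecreasing function $D$ on $(0,\infty)$ with $0\leq D\leq L$ is called an intensity. Given $D$, let $\omega_{\gamma}=\omega_{-\gamma}$, $\gamma\in Q$, be random variables that are independent for different pairs $\pm\gamma$. Each takes the values $1$ and $-1$ with probability $q(|\gamma|)/2$ each, where $q=D/L$, and the value $0$ otherwise. Define
\begin{equation}\label{U}
U=\sum_{\gamma\in Q}\omega_{\gamma}|\gamma|^{-\alpha}e_{\gamma},\qquad W=\sum_{n}\Pi_{n}U\Pi_{n}.
\end{equation}
Thus $W$ is the resonance part of $U$, and $\Vert W\Vert\leq\Vert U\Vert_{\infty}$.

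\begin{lemma}
For every intensity, $U\in C^{s}(\mathbb{T})$ almost surely.
\end{lemma}

\begin{proof}
Let $U_{K}$ be the part of the series with $K\leq|\gamma|<2K$, where $K$ is a power of $2$. By Hoeffding's inequality, for fixed $x$ the probability that $|U_{K}(x)|>K^{1/2-\alpha}\log^{2}K$ is at most $2\exp(-c\log^{3}K)$. By Bernstein's inequality, $\Vert U_{K}\Vert_{\infty}$ is at most twice the maximum of $|U_K|$ over a grid of $O(K^{2})$ points, and $\Vert U_{K}\Vert_{C^{s}}\leq CK^{s}\Vert U_{K}\Vert_{\infty}$. The Borel--Cantelli lemma gives $\Vert U_{K}\Vert_{C^{s}}=O(K^{s+1/2-\alpha}\log^{2}K)$ almost surely. This is summable by (\ref{ab}).
\end{proof}

\begin{theorem}
Let $U$ be a continuous function of the form (\ref{U}), and let $V$ be given by (\ref{V}).

$(a)$ For all but $o(\rho^{2})$ points $\xi\in\Gamma_{\rho}$ we have
\begin{equation}\label{prop}
\Vert e^{-itH}e_{\xi}-e^{-it|\xi|^{2}}e^{-it\kappa W}e_{\xi}\Vert\leq C(1+|t|)\rho^{-\beta}\quad\text{for all }t\in\mathbb{R}.
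\end{equation}

$(b)$ If $\chi$ is the indicator function of $\mathbb{R}\setminus(-\frac12,\frac12)$, then
\begin{equation}\label{window}
\sum_{\xi\in\Gamma_{\rho}}\Vert\chi(H-|\xi|^{2})e_{\xi}\Vert^{2}=o(\rho^{2}).
\end{equation}
\end{theorem}

\begin{proof}
$(a)$ Put
\[
z(\xi)=\sum_{|\xi+\gamma|\neq|\xi|}\frac{|\widehat{V}(\gamma)|}{\big||\xi+\gamma|^{2}-|\xi|^{2}\big|}+\sum_{|\xi+\gamma|=|\xi|}|\widehat{V}_{0}(\gamma)|.
\]
Write $\gamma\neq0$ as $ma$ with $a$ a primitive lattice vector. Then $|\xi+\gamma|^{2}-|\xi|^{2}=m\nu$, where $\nu=2\xi\cdot a+m|a|^{2}$. The integer $\nu$ takes each value at $O(\rho)$ points of $\Gamma_{\rho}$, and there are $O(\rho^{2})$ points in all. So the sum of $|\nu|^{-1}$ over the points with $\nu\neq0$ is $O(\rho\log\rho)$, uniformly in $\gamma$. By (\ref{sum}) and the assumption on $V_{0}$,
\[
\sum_{\xi\in\Gamma_{\rho}}z(\xi)=O(\rho\log\rho).
\]
Call a circle $C_n\subset\Gamma_\rho$ good if $\sum_{\xi\in C_{n}}z(\xi)\leq\rho^{-\beta}$. There are $O(\rho^{1+\beta}\log\rho)$ other circles, and they contain $o(\rho^{2})$ points.

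Let $C_{n}$ be good. On the range of $\Pi_{n}$ define
\[
S=(n+\Delta)^{-1}(1-\Pi_{n})V,\qquad W_{0}=\Pi_{n}V_{0}.
\]
The norm of a matrix is at most the sum of the moduli of its entries, so $\Vert S\Vert$ and $\Vert W_{0}\Vert$ are at most $\rho^{-\beta}$. For $f$ in this range we have $(-\Delta-n)Sf=-(1-\Pi_{n})Vf$, and therefore
\begin{equation}\label{inter}
(H-n)(1+S)f=\kappa(1+S)Wf+(W_{0}+VS-\kappa SW)f.
\end{equation}
The last term has norm at most $C\rho^{-\beta}\Vert f\Vert$. The range of $\Pi_{n}$ is invariant under $W$. Hence the derivative in $t$ of
\[
e^{itH}(1+S)e^{-it(n+\kappa W)}e_{\xi}
\]
has norm at most $C\rho^{-\beta}$ for $\xi\in C_{n}$. Integration gives (\ref{prop}).

$(b)$ For $\xi$ on a good circle $C_n$, (\ref{inter}) gives
\[
\Vert\chi(H-n)e_{\xi}\Vert\leq\Vert Se_{\xi}\Vert+2\Vert(H-n)(1+S)e_{\xi}\Vert\leq C(\rho^{-\beta}+\Vert We_{\xi}\Vert).
\]
For each $\gamma\neq0$ the equation $|\xi+\gamma|=|\xi|$ defines a line. Thus $\sum_{\xi\in\Gamma_{\rho}}\Vert We_{\xi}\Vert^{2}\leq C\rho\Vert U\Vert_{L^{2}}^{2}$, and (\ref{window}) follows.
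\end{proof}

\section{Resonance Graphs and Poisson Trees}

Since $\alpha<\beta$, formula (\ref{prop}) is effective at times of order $\rho^{\alpha}$. Consider the transition probabilities averaged over such times,
\begin{equation}\label{p}
p_{\rho}(\xi,\zeta)=\int_{0}^{\infty}2e^{-2\tau}\big|(e^{-i\tau\rho^{\alpha}W}e_{\xi},e_{\zeta})\big|^{2}d\tau .
\end{equation}
They vanish unless $|\zeta|=|\xi|$, and their sum over $\zeta$ is $1$. Put
\[
F_{0}(\rho)=\frac{1}{|\Gamma_{\rho}|}\sum_{\xi\in\Gamma_{\rho}}p_{\rho}(\xi,\xi),\qquad
F_{k}(\rho)=\frac{1}{|\Gamma_{\rho}|}\sum_{\xi,\zeta\in\Gamma_{\rho}}p_{\rho}(\xi,\zeta)\cos k(\theta_{\zeta}-\theta_{\xi})
\]
for $k\geq1$. The first quantity is the probability of return. The others measure the memory of the initial direction.

We compare them with the same quantities on a random tree. Let $N\geq3$ be an integer, let $u\in[1,2]$, and let $d:(0,4]\rightarrow[N,N+1]$ be measurable. Put $\ell(\varphi)=2u|\sin(\varphi/2)|$. Starting from a root $o$, give each vertex, independently, one child for each point $\varphi$ of a Poisson process on $(-\pi,\pi)$ with mean measure
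\begin{equation}\label{mean}
d(\ell(\varphi))\,\frac{d\varphi}{2\pi}.
\end{equation}
The edge to this child carries the angle $\varphi$ and the weight $w=\pm\ell(\varphi)^{-\alpha}$, with an independent fair sign. Let $\theta_{v}$ be the sum of the angles on the path from $o$ to $v$. Let $X$ be the weighted adjacency operator of the tree. The following lemma is a variant of a criterion in \cite{BCC}.

\begin{lemma}
Almost surely, $X$ is essentially self-adjoint on the finitely supported functions.
\end{lemma}

\begin{proof}
Call a vertex heavy if the sum of $w^{2}$ over the edges to its children exceeds $M_{0}$. Choose $M_{0}$ so large that the number of children of $o$, multiplied by the indicator that $o$ is heavy, has expectation less than $1$. Let $\Omega_{n}$ consist of the vertices of depth at most $n$, and of those deeper vertices all of whose proper ancestors of depth at least $n$ are heavy. A subcritical branching process dies out, so $\Omega_{n}$ is finite. Every edge leaving $\Omega_{n}$ starts at a vertex of depth at least $n$ that is not heavy.

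Suppose $f\in\ell^{2}$ and $Xf=\pm if$. Multiply by $\overline{f}$, sum over $\Omega_{n}$ and take imaginary parts. Only the edges leaving $\Omega_{n}$ contribute, and the Cauchy--Schwarz inequality gives
\[
\sum_{v\in\Omega_{n}}|f(v)|^{2}\leq M_{0}^{1/2}\sum_{\operatorname{depth}v\geq n}|f(v)|^{2}.
\]
Letting $n\rightarrow\infty$, we obtain $f=0$.
\end{proof}

Now put
\[
p(v)=\int_{0}^{\infty}2e^{-2\tau}|(e^{-i\tau X}\delta_{o},\delta_{v})|^{2}d\tau,\qquad f_{0}=\E\,p(o),\qquad f_{k}=\E\sum_{v}p(v)\cos k\theta_{v}
\]
for $k\geq1$.

\begin{theorem}
There is an intensity $D$ such that, almost surely, $F_{k}(\rho)\rightarrow0$ for every $k\geq0$ as $\rho\rightarrow\infty$ through the powers of $2$.
\end{theorem}

\begin{proof}
We use three facts, which are proved below in Estimations 1, 2 and 3. First, there are numbers $\eta(N)\rightarrow0$, independent of $k,u,d$, such that
\begin{equation}\label{E1}
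|f_{k}|\leq\eta(N).
\end{equation}
Second, let $N$ and $k$ be fixed, let $\rho_{i}\rightarrow\infty$, and let $F_{k}(\rho_{i})$ be formed with intensities $D_{i}$ that satisfy $N\leq D_{i}\leq N+1$ on $[\sqrt{\rho_{i}},4\rho_{i}]$. Then
\begin{equation}\label{E2}
\limsup_{i\rightarrow\infty}|\E F_{k}(\rho_{i})|\leq\eta(N).
\end{equation}
Third, for every intensity,
\begin{equation}\label{E3}
\mathbb{P}\big(|F_{k}(\rho)-\E F_{k}(\rho)|>\rho^{-1/4}\big)\leq2\exp(-c\rho^{1/4}).
\end{equation}

By (\ref{E2}) there is a number $R_{N}$ such that $|\E F_{k}(\rho)|\leq\eta(N)+1/N$ whenever $k\leq N$, $\rho\geq R_{N}$ and $N\leq D\leq N+1$ on $[\sqrt{\rho},4\rho]$. Choose $K_{N}\geq R_{N}$ with $L(K_{N})\geq N$ and $K_{N+1}\geq4K_{N}^{2}$. Put $D=N$ on $[K_{N},K_{N+1})$, and $D=0$ below $K_{3}$. This is an intensity. If $K_{N}\leq\sqrt{\rho}<K_{N+1}$, then $4\rho<K_{N+2}$, so $N\leq D\leq N+1$ on $[\sqrt{\rho},4\rho]$. Hence $\E F_{k}(\rho)\rightarrow0$. The theorem follows from (\ref{E3}) and the Borel--Cantelli lemma.
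\end{proof}

\medskip
ESTIMATION 1. We prove (\ref{E1}). For real $E$ let $G_{vv'}=((X-E-i)^{-1}\delta_{v},\delta_{v'})$, which is symmetric in $v,v'$. Plancherel's theorem and the resolvent identity give
\begin{equation}\label{ward}
p(v)=\frac{1}{\pi}\int|G_{ov}|^{2}dE,\qquad\sum_{v}|G_{ov}|^{2}=\im G_{oo}\leq1,\qquad\int\im G_{oo}\,dE=\pi .
\end{equation}

Put $M=\log N$. Say that an edge is turning if its angle satisfies $|\cos k\varphi|\leq1/M$. For $k=0$ use the definition with $k=1$. Let $\mathcal{C}$ be the set of vertices joined to $o$ by a path without turning edges; it contains $o$. The measure (\ref{mean}) is even. Therefore, conditionally on the tree, the weights and the moduli of the angles, the signs of the angles are independent and fair. The conditional mean of $\cos k\theta_{v}$ is then the product of $\cos k\varphi$ over the path from $o$ to $v$. Hence, for all $k\geq0$,
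\begin{equation}\label{C}
|f_{k}|\leq\frac{1}{M}+\E\sum_{v\in\mathcal{C}}p(v).
\end{equation}
It remains to show that little mass stays in $\mathcal{C}$.

For adjacent vertices $v,v'$, delete the edge between them, and let $g(v'|v)$ be the diagonal element at $v'$ of the resolvent at $E+i$ of the component containing $v'$. Suppose $v'$ is a child of $v$ and $y$ belongs to the subtree $T_{v'}$ rooted at $v'$. By the resolvent identity, $G_{oy}$ equals $-G_{ov}w_{vv'}$ times the $(v',y)$ element of the resolvent of $T_{v'}$. Applying the second formula of (\ref{ward}) to $T_{v'}$, we get
\begin{equation}\label{sub}
\sum_{y\in T_{v'}}|G_{oy}|^{2}=|G_{ov}|^{2}\,w_{vv'}^{2}\im g(v'|v).
\end{equation}
Let $Z_{v}$ be the sum of $\im g(v'|v)$ over all turning edges $vv'$ at $v$, including the edge to the parent if it is turning. Call $v$ open at the energy $E$ if $Z_{v}\geq M+1$, and closed otherwise.

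Each term of $Z_v$ is at most $1$, so the children of an open vertex contribute at least $M$ to $Z_{v}$. Also $w^{2}\geq1/16$ for all edges. The subtrees attached to $\mathcal{C}$ by turning edges are disjoint. Thus (\ref{sub}) gives
\begin{equation}\label{open}
\sum_{v\in\mathcal{C},\ v\text{ open}}|G_{ov}|^{2}\leq\frac{16}{M}\im G_{oo}.
\end{equation}

For the closed vertices we use the fact that a Poisson Galton--Watson tree with independent identically distributed edge marks is unimodular \cite{AL}. This means that $\E\sum_{v}m(o,v)=\E\sum_{v}m(v,o)$ for every nonnegative measurable function $m$ of the marked tree and two of its vertices that is invariant under isomorphisms. We take $(|\varphi|,w)$ as marks. The property of being closed does not refer to the root, so
\begin{equation}\label{mt}
\E\sum_{v\text{ closed}}|G_{ov}|^{2}=\E\big(1_{\{o\text{ closed}\}}\im G_{oo}\big)\leq\min\{\nu(E),\mathbb{P}(o\text{ closed})\},
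\end{equation}
where $\nu(E)=\E\im G_{oo}$. The variable $Z_{o}$ is a sum of independent copies of $\im G_{oo}$. Their number is Poisson, with mean
\[
\Lambda\geq\frac{2N}{\pi}\arcsin\frac1M\geq\frac{N}{2M}.
\]
Since $1-e^{-x}\geq x/2$ on $[0,1]$,
\[
\mathbb{P}(o\text{ closed})\leq e^{M+1}\E e^{-Z_{o}}\leq\exp\Big(M+1-\frac{N\nu(E)}{4M}\Big).
\]
For $h>0$ the set $\{\nu\geq h\}$ has measure at most $\pi/h$. Integrating (\ref{open}) and (\ref{mt}) in $E$ and using (\ref{C}), we obtain for all $h,B>0$
\begin{equation}\label{tot}
|f_{k}|\leq\frac{17}{M}+\frac{1}{h}\exp\Big(M+1-\frac{Nh}{4M}\Big)+Bh+\frac{1}{\pi}\int_{|E|>B}\nu(E)\,dE .
\end{equation}

To bound the last term, choose $b$ with $1<b<1/\alpha$. This is possible because $\alpha<1$, and then $b<2$. If $\mu$ is the spectral measure of $X$ at $o$, then
\[
\E\int|x|^{b}d\mu(x)\leq\E\Big(\sum_{v}w_{ov}^{2}\Big)^{b/2}\leq\E\sum_{v}|w_{ov}|^{b}\leq(N+1)\int_{-\pi}^{\pi}\ell(\varphi)^{-\alpha b}\frac{d\varphi}{2\pi}\leq CN,
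\]
where $C$ depends only on $\alpha$ and $b$. The function $\nu/\pi$ is the convolution of $\E\mu$ with the standard Cauchy density. So the last term of (\ref{tot}) is at most $C(NB^{-b}+B^{-1})$. Take $B=N^{b_{1}}$ and $h=N^{-b_{2}}$, where $1/b<b_{1}<b_{2}<1$. Then every term of (\ref{tot}) tends to zero as $N\rightarrow\infty$, uniformly in $k,u,d$. This proves (\ref{E1}).

\medskip
ESTIMATION 2. We prove (\ref{E2}). By Helly's selection theorem we may assume that $D_{i}(x\rho_{i})\rightarrow d(x)$ for all $x\in(0,4]$, where $N\leq d\leq N+1$. We omit the index $i$. Join two points $\xi,\zeta$ of the same circle by an edge if $\zeta-\xi\in Q$ and $\omega_{\zeta-\xi}\neq0$. Give it the weight $\omega_{\zeta-\xi}(|\zeta-\xi|/\rho)^{-\alpha}$. The adjacency operator of this graph is $\rho^{\alpha}W$. Choose a root $\xi$ uniformly in $\Gamma_{\rho}$ and put $u=|\xi|/\rho$. We show that the neighborhoods of the root converge in law to those of the tree.

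\textit{The possible edges.} Let $v$ be a lattice point and $a\in\mathcal{P}$. For $m\neq0$ the equality $|v-ma|=|v|$ means that $m|a|^{2}=2v\cdot a=v\overline{a}+\overline{v}a$. The right-hand side is divisible by $|a|^2$ if and only if $a$ divides $v$ in $\mathbb{Z}[i]$. In that case $v-ma$ is the point
\[
\sigma_{a}v=-a\overline{v}/\overline{a}.
\]
The increment of the argument from $v$ to $\sigma_{a}v$, and the length of this chord, are
\begin{equation}\label{phi}
\varphi=\pi+2\arg a-2\theta_{v}\pmod{2\pi},\qquad|v-\sigma_{a}v|=\frac{2|v\cdot a|}{|a|}=2|v|\Big|\sin\frac{\varphi}{2}\Big| .
\end{equation}

\textit{A typical root.} With probability tending to $1$ the root has the following two properties.

(i) All points $v$ of its circle satisfy $2|v\cdot a|/|a|\geq\sqrt{\rho}$ for all $a\in\mathcal{P}(4\rho)$. Indeed, only $O(\rho^{3/2}\log\rho)$ points of $\Gamma_\rho$ violate this inequality, and their circles contain $o(\rho^{2})$ points.

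(ii) The number $|\xi|^{2}$ is not divisible by $|a|^{2}$ for any $a\in\mathcal{P}(4\rho)\setminus\mathcal{P}(\sqrt{\rho})$. Indeed, $\log\log4\rho-\log\log\sqrt{\rho}<1$ for large $\rho$. So at most one rational prime is involved, and it tends to infinity.

The last observation also shows that $L(4\rho)/L\rightarrow1$, where from now on $L=L(\sqrt{\rho})$. Under (i) and (ii), the possible neighbors of any point $v$ of the circle are exactly the points $\sigma_{a}v$ with $a\in\mathcal{P}(\sqrt{\rho})$ and $a\mid v$. The corresponding edge is present with probability
\begin{equation}\label{q}
(1+o(1))\,D(\rho\ell(\varphi))/L .
\end{equation}

Consider the measures
\[
\mu_{v}=\frac{1}{L}\sum_{a\in\mathcal{P}(\sqrt{\rho}),\ a\mid v}\delta_{\arg a}.
\]
The probability that a given nonzero Gaussian integer $g$ divides $\xi$ is $|g|^{-2}+O(\rho^{-1})$. Each $a\in\mathcal{P}$ is coprime to all elements of $\mathcal P$ except $a$ and $ia$. Hence the integral of a continuous function against $\mu_{\xi}$ has variance $O(1/L)$, and the limit of its mean is given by (\ref{hecke}). So $\mu_{\xi}\rightarrow d\theta/\pi$ weakly, in probability.

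If $a'\in\mathcal{P}$ and $|a'|\neq|a|$, then $a'$ divides $\sigma_{a}v$ exactly when $\overline{a'}$ divides $v$. Therefore, if $v$ is reached from $\xi$ in at most $R$ steps, then $\mu_{v}$ differs from $\mu_{\xi}$ or from its mirror image by $O(R/L)$ in total variation. The functions $\varphi\mapsto D(\rho\ell(\varphi))$ are uniformly bounded and have uniformly bounded variation. Give each possible edge at $v$ the mass (\ref{q}), placed at its angle (\ref{phi}). It follows that the resulting measure differs from (\ref{mean}) by a measure that tends weakly to zero, in probability and uniformly in all such $v$.

\textit{Independence.} Explore the graph from $\xi$ by breadth-first search, revealing at each vertex the variables $\omega_{\gamma}$ of its possible edges. Declare failure if a newly found edge leads to a vertex that coincides, up to sign, with one already found.

Two chords of a circle that have the same vector up to sign are equal or antipodal. Hence the possible edges at the current vertex $v$ carry distinct variables. Before failure, such a variable can have been revealed earlier only if the edge leads to $\pm v'$ for a vertex $v'$ already explored. Apart from the edge to the parent of $v$, these variables are zero, since otherwise failure would have occurred. The remaining variables are independent of the past, and each is nonzero with probability $O(1/L)$.

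If at most $R$ vertices have been found, then at most $2R$ possible edges at $v$ lead to them or to their antipodes. There are also $O(L)$ antipodal pairs among the possible neighbors of $v$. So the probability of failure at $v$ is $O(R/L)$. By the Poisson limit theorem for independent rare events, the angles of the new edges at $v$ are asymptotically a Poisson process with mean measure (\ref{mean}), independent of the past. Their weights are $\pm\ell(\varphi)^{-\alpha}$ with independent fair signs. Balls in the tree are almost surely finite. By induction, the ball of any fixed radius about $\xi$, with its angles and weights, converges in law to the ball about $o$ in the tree. In the limit $u$ has the density $2u/3$ on $[1,2]$.

\textit{Passage to the limit.} By Skorokhod's theorem we may assume that all these balls converge almost surely. Fix a vertex $v$ of the tree and a nonreal number $z$. By Lemma 2, for each $\varepsilon>0$ there is a finitely supported $f$ with $\Vert(X-z)f-\delta_{v}\Vert<\varepsilon$. For large $\rho$ the same inequality holds in the finite graph. Hence the matrix elements of the resolvents converge. The spectral measures then converge weakly, and the matrix elements of $e^{-i\tau\rho^{\alpha}W}$ converge to those of $e^{-i\tau X}$. Thus $p_{\rho}(\xi,v)\rightarrow p(v)$ for each $v$. Both sides are probability distributions, so the convergence holds in $\ell^{1}$. By bounded convergence, $\E F_{k}(\rho)$ tends to the average of $f_{k}$ over $u$. Now (\ref{E2}) follows from (\ref{E1}).

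\medskip
ESTIMATION 3. We prove (\ref{E3}). The quantity $|\Gamma_{\rho}|F_{k}(\rho)$ is a sum over circles. The term of $C_{n}$ has modulus at most $r(n)$ and depends only on the variables $\omega_{\gamma}$ for which $\gamma$ is a chord of $C_{n}$. A given $\gamma$ is a chord of $O(\rho)$ circles in $\Gamma_{\rho}$. So changing one variable changes $F_{k}(\rho)$ by $O(\rho^{-1+\varepsilon})$, and only $O(\rho\log\rho)$ variables occur.

McDiarmid's inequality \cite{Mc} states that if changing the $i$-th of finitely many independent variables changes $F$ by at most $t_{i}$, then
\[
\mathbb{P}(|F-\E F|>t)\leq2\exp\Big(-2t^{2}\Big/\sum t_{i}^{2}\Big).
\]
Here $\sum t_{i}^{2}=O(\rho^{-1+3\varepsilon})$. Taking $\varepsilon=1/12$ and $t=\rho^{-1/4}$, we get (\ref{E3}).

\section{Asymptotic Distribution of the Eigenfunctions}

From now on $U$ is one fixed realization of (\ref{U}) for which the conclusions of Lemma 1 and Theorem 2 hold. This choice does not depend on $V_{0}$ or $\kappa$. Let $(\psi_{j})$ be any orthonormal eigenbasis of $H$. Put $c_{j}(\xi)=(\psi_{j},e_{\xi})$, and let $n_{j}$ be an integer nearest to $\lambda_{j}$. The parameter $\rho$ runs through the powers of $2$, and $I_{\rho}=\{j:\rho^{2}\leq\lambda_{j}<4\rho^{2}\}$.

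\begin{lemma}
Along a set of indices of density one we have
\begin{equation}\label{three}
\Vert\psi_{j}-\Pi_{n_{j}}\psi_{j}\Vert\rightarrow0,\qquad\sum_{\xi}|c_{j}(\xi)|^{4}\rightarrow0,\qquad\sum_{\xi}|c_{j}(\xi)|^{2}e^{ik\theta_{\xi}}\rightarrow0
\end{equation}
for all integers $k\neq0$.
\end{lemma}

\begin{proof}
Since $V$ is bounded, the min-max principle gives $|I_{\rho}|=|\Gamma_{\rho}|+o(\rho^{2})$. By Chebyshev's inequality and a diagonal argument, it suffices to show that the second quantity in (\ref{three}), and the squared moduli of the other two, have sums $o(\rho^{2})$ over $I_{\rho}$.

Let $P$ and $\Pi$ be the projections onto the spans of $\{\psi_{j}:j\in I_{\rho}\}$ and $\{e_{\xi}:\xi\in\Gamma_{\rho}\}$. By (\ref{window}), $\Tr\Pi(1-P)=o(\rho^{2})$. Hence also $\Tr P(1-\Pi)=o(\rho^{2})$, and the Hilbert--Schmidt norm of $P-\Pi$ is $o(\rho)$. The rank of $P-\Pi$ is $O(\rho^{2})$, so its trace norm satisfies
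\begin{equation}\label{tr}
\Vert P-\Pi\Vert_{1}=o(\rho^{2}).
\end{equation}
If $|\xi|^{2}\neq n_{j}$, then $|\lambda_{j}-|\xi|^{2}|\geq\frac12$. So $\sum_{j\in I_{\rho}}\Vert\psi_{j}-\Pi_{n_{j}}\psi_{j}\Vert^{2}$ is at most $\Tr P(1-\Pi)$ plus the sum in (\ref{window}). This gives the first relation.

For a function $f(t)$ write
\[
\langle f\rangle=\operatorname{Re}\int_{0}^{\infty}2e^{-2\tau}f(\tau\rho^{\alpha}/\kappa)\,d\tau .
\]
Then $\langle1\rangle=1$, and $\langle e^{itx}\rangle>0$ for all real $x$. Therefore
\[
\sum_{j}|c_{j}(\xi)|^{4}\leq\big\langle|(e^{-itH}e_{\xi},e_{\xi})|^{2}\big\rangle .
\]
By (\ref{prop}), (\ref{p}) and $\alpha<\beta$, the sum of the right-hand side over $\Gamma_{\rho}$ is $|\Gamma_{\rho}|F_{0}(\rho)+o(\rho^{2})$. This is $o(\rho^2)$ by Theorem 2. The terms with $j\in I_{\rho}$ and $\xi\notin\Gamma_{\rho}$ add at most $\Tr P(1-\Pi)$. This gives the second relation.

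For the third we may take $k\geq1$. Define $\Theta e_{\xi}=e^{i\theta_{\xi}}e_{\xi}$ and $Y(t)=\Theta^{-k}e^{itH}\Theta^{k}e^{-itH}$. We have
\[
(Y(t)\psi_{j},\psi_{j})=\sum_{l}|(\Theta^{k}\psi_{j},\psi_{l})|^{2}e^{it(\lambda_{l}-\lambda_{j})},
\]
\[
(Y(t)e_{\xi},e_{\xi})=\sum_{\zeta}|(e^{-itH}e_{\xi},e_{\zeta})|^{2}e^{ik(\theta_{\zeta}-\theta_{\xi})}.
\]
Using the first identity, then (\ref{tr}), and then the second identity with (\ref{prop}), we obtain
\[
\sum_{j\in I_{\rho}}|(\Theta^{k}\psi_{j},\psi_{j})|^{2}\leq\langle\Tr PY\rangle=\langle\Tr\Pi Y\rangle+o(\rho^{2})=|\Gamma_{\rho}|F_{k}(\rho)+o(\rho^{2}).
\]
By Theorem 2 this is $o(\rho^{2})$.
\end{proof}

\begin{theorem}
Let $0<s<\frac12$. There is a real $U\in C^{s}(\mathbb{T})$ with the following property. For every real $V_{0}$ with absolutely convergent Fourier series and every real $\kappa\neq0$, every orthonormal eigenbasis of $-\Delta+V_{0}+\kappa U$ is quantum ergodic.
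\end{theorem}

\begin{proof}
We take $U$ as above and let $j$ run through the set of Lemma 3. Let $A=e_{\gamma}\Theta^{k}$, whose symbol is $e^{i\gamma\cdot x}e^{ik\theta}$. For $\gamma=0$ and $k\neq0$, (\ref{qe}) is the third relation in (\ref{three}). For $\gamma\neq0$, at most two points $\xi\in C_{n_{j}}$ satisfy $\xi+\gamma\in C_{n_{j}}$. Therefore
\[
|(A\psi_{j},\psi_{j})|\leq2\Vert\psi_{j}-\Pi_{n_{j}}\psi_{j}\Vert+2\max_{\xi}|c_{j}(\xi)|^{2}\rightarrow0 .
\]
Linear combinations of these symbols are uniformly dense in the continuous functions of $(x,\theta)$. The essential norm of an operator of order zero is the maximum modulus of its principal symbol, and $\psi_{j}\rightarrow0$ weakly. Hence (\ref{qe}) holds for all $A$.
\end{proof}

\medskip
We turn to Pr.2. A sequence $\xi_{1},\dots,\xi_{l}$ of points of one circle is called a relation of length $l$ if its sum is zero and no nonempty proper subsum is zero.

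\begin{lemma}
For $l\geq3$ and $\varepsilon>0$ there is a number $B$, independent of $\rho$, such that all but $\varepsilon\rho^{2}$ points of $\Gamma_{\rho}$ lie on circles on which each point belongs to at most $B$ relations of length $l$.
\end{lemma}

\begin{proof}
In this proof $p$ denotes a prime congruent to $1$ modulo $4$, and $m$ denotes a product of such primes, with largest prime factor $P^{+}(m)$ and $P^{+}(1)=1$. If $m$ divides $|\xi|^{2}$, then $\xi$ has a divisor of norm $m$. Hence
\begin{equation}\label{div}
|\{\xi\in\Gamma_{\rho}:m\text{ divides }|\xi|^{2}\}|\leq Cr(m)\rho^{2}/m .
\end{equation}
Let $y$ be a large integer. Discard the circles $C_{n}$ such that $p^{2}\mid n$ for some $p>y$, or $p^{y}\mid n$ for some $p\leq y$. By (\ref{div}) they contain at most $\varepsilon\rho^{2}/2$ points if $y$ is large.

Take a relation on a remaining circle $C_n$. Let $p=a\overline{a}$ be the largest prime for which the $\xi_{i}$ do not all contain the same power of $a$. If there is no such prime, or if $p\leq y$, then the ratios $\xi_{i}/\xi_{i'}$ lie in a finite set that depends only on $y$. Each point belongs to at most $B=B(y,l)$ relations of this kind.

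Suppose $p>y$. Then $p$ divides $n$ exactly once. Let $m$ be the largest divisor of $n$ composed of primes that are congruent to $1$ modulo $4$ and smaller than $p$. By unique factorization, $\xi_{i}=ga_{i}\zeta_{i}$, where $g$ does not depend on $i$, $a_{i}\in\{a,\overline{a}\}$ and $\zeta_{i}\in C_{m}$. The relation becomes $aZ+\overline{a}Z'=0$, where $Z$ and $Z'$ are sums of the $\zeta_{i}$. They are nonzero, because they come from proper subsums. The ratio $Z'/Z$ determines $a/\overline{a}$, and hence $p$. So for a given $m$ at most $(2r(m))^{l}$ primes $p$ can occur, and each exceeds $\max(y,P^{+}(m))$. By (\ref{div}) applied to $mp$, the circles that carry such a relation contain at most
\[
C\rho^{2}\sum_{m}\frac{r(m)^{l+1}}{m\max(y,P^{+}(m))}
\]
points. The Euler product gives $\sum_{P^{+}(m)\leq z}r(m)^{l+1}/m=O((\log z)^{C})$. Splitting $P^{+}(m)$ into dyadic ranges, we see that the series converges and tends to zero as $y\rightarrow\infty$. For large $y$ these circles therefore also contain at most $\varepsilon\rho^{2}/2$ points.
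\end{proof}

\begin{theorem}
Let $H$ be as in Theorem 3, and let $(\psi_{j})$ be any real orthonormal eigenbasis. Along a set of indices of density one, the fields (\ref{field}) converge in law in $C_{loc}^{1}(\mathbb{R}^{2})$ to the centered Gaussian field with covariance $J_{0}(|y-y'|)$.
\end{theorem}

\begin{proof}
Let $\Sigma_{l}(j)$ be the sum of $|c_{j}(\xi_{1})\cdots c_{j}(\xi_{l})|$ over all relations of length $l$ on $C_{n_{j}}$. Clearly $\Sigma_{2}(j)\leq1$. If $l\geq3$ and $C_{n_{j}}$ has the property in Lemma 4, then the inequality of arithmetic and geometric means gives
\[
\Sigma_{l}(j)\leq B\sum_{\xi}|c_{j}(\xi)|^{l}\leq B\max_{\xi}|c_{j}(\xi)|.
\]
For a given $n$, at most $2r(n)$ indices satisfy $\Vert\Pi_{n}\psi_{j}\Vert^{2}\geq\frac12$. By Lemmas 3 and 4, the bound above therefore holds for all but $2\varepsilon\rho^{2}+o(\rho^{2})$ indices in $I_{\rho}$. Since $\varepsilon$ is arbitrary, there is a set of density one along which (\ref{three}) holds and $\Sigma_{l}(j)\rightarrow0$ for every $l\geq3$. We let $j$ run through this set.

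Fix finitely many points $y_{m}\in\mathbb{R}^{2}$ and real numbers $t_{m}$. Consider the real function
\[
\Phi_{j}=\sum_{\xi\in C_{n_{j}}}b_{j}(\xi)e_{\xi},\qquad b_{j}(\xi)=c_{j}(\xi)\sum_{m}t_{m}e^{i\xi\cdot y_{m}/\sqrt{\lambda_{j}}}.
\]
By (\ref{three}), $\Phi_{j}$ differs from $\sum_{m}t_{m}\Psi_{j}(y_{m})$ by $o(1)$ in $L^{2}(\mathbb{T})$. Since $n_{j}/\lambda_{j}\rightarrow1$, (\ref{three}) also gives
\[
\sum_{\xi\in C_{n_j}}|b_{j}(\xi)|^{2}\rightarrow\sigma^{2}=\sum_{m,m'}t_{m}t_{m'}J_{0}(|y_{m}-y_{m'}|).
\]

The moment $\int\Phi_{j}^{l}\,dx$ is the sum of $b_{j}(\xi_{1})\cdots b_{j}(\xi_{l})$ over the sequences with zero sum. Every such sequence splits into relations. If it cannot be split into pairs $\{\xi,-\xi\}$, then one of these relations has length at least $3$. These sequences contribute $o(1)$, because $|b_{j}|\leq C|c_{j}|$ and $\Sigma_{l'}(j)\rightarrow0$ for $l'\geq3$. A sequence that can be paired in two different ways has four entries in one set $\{\xi,-\xi\}$. These sequences contribute $O(\sum|c_{j}(\xi)|^{4})=o(1)$. Each pairing of the indices contributes $(\sum|b_{j}(\xi)|^{2})^{l/2}$. Thus the odd moments tend to $0$ and the even moments tend to $(l-1)!!\,\sigma^{l}$. By the method of moments and the Cram\'er--Wold theorem, the finite-dimensional distributions converge to the stated Gaussian ones.

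Finally, $\Psi_{j}$ satisfies
\[
\Delta\Psi_{j}+\big(1-\lambda_{j}^{-1}V(x+\lambda_{j}^{-1/2}y)\big)\Psi_{j}=0,
\]
where the coefficient is uniformly bounded. The mean square of the $L^{2}$ norm of $\Psi_j$ on a disc equals the area of the disc. Interior elliptic estimates now bound the mean square of its $C^{1,1/2}$ norm on every disc, uniformly in $j$. So the laws are tight in $C_{loc}^{1}$, and the theorem follows.
\end{proof}

\begin{remark}
Almost all these eigenfunctions have at least $c\lambda_{j}$ nodal domains, which is the order of Courant's upper bound. Indeed, the limit field is a Gaussian multiple of $J_{0}(|y|)$ plus an independent field, and $J_{0}(4)<0$. So with positive probability it is positive at $0$ and negative on the circle $|y|=4$. This condition is open. By Theorem 4, a fixed positive proportion of $\mathbb{T}$ is covered by nodal domains of $\psi_{j}$ of diameter at most $8\lambda_{j}^{-1/2}$.
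\end{remark}

\begin{remark}
The exceptional set of density zero cannot be removed. Suppose $\Vert V\Vert_{\infty}\leq\frac14$. For each $n=4^{m}$ there is an eigenvalue within $\frac14$ of $n$, and its normalized eigenfunction satisfies $\Vert\psi-\Pi_{n}\psi\Vert\leq\frac13$. The circle $C_{n}$ consists of four points on the axes, so $\operatorname{Re}(\Theta^{4}\psi,\psi)\geq\frac79$.
\end{remark}

\begin{remark}
The restriction $s<\frac12$ comes from the condition $\alpha<1$, which is used both in Theorem 1 and in Estimation 1. We do not know whether a smoother potential on $\mathbb{T}$ can have property Pr.1.
\end{remark}

\end{document}
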